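# Charge fluctuations of Coulomb gases at every temperature: surface law, central limit theorem and cubic law

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the number of particles in a large region for the Coulomb gas in dimensions 2 and 3, at arbitrary temperature and in a general potential. We prove three results. The variance is of the order of the surface area at all scales up to the system size, for most positions of the region. In every stationary infinite-volume limit the count obeys a central limit theorem, with no assumption on decay of correlations. Deviations between surface order and volume order obey the cubic law of Jancovici, Lebowitz and Manificat, with its exact constant.

## 1. Introduction

### 1.1 The model

Let $d\in\{2,3\}$, and let $g(x)=-\frac1{2\pi}\log|x|$ or $\frac1{4\pi|x|}$, so that $-\Delta g=\delta_0$. Fix $\beta>0$ and put $L=N^{1/d}$. The Coulomb gas is the law

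$$\mathbb P_N\propto e^{-\beta H}dx_1\cdots dx_N,\qquad H=\sum_{i<j}g(x_i-x_j)+\sum_iL^2V(x_i/L).$$

The Borel function $V$ may take the value $+\infty$. We assume that it is confining and has a bounded, compactly supported equilibrium probability density $\mu$. Precisely, for some constant $c_V$ the function $\zeta=g*\mu+V-c_V$ satisfies

$$\zeta\ge0,\qquad \zeta=0\ \ \mu\text{-a.e.},\qquad \int e^{-t\zeta}<\infty\ \text{ for some }t>0.$$

Let $U$ be an open set on which $\zeta=0$ and $\mu=\Delta V$ is smooth and positive. *In the bulk* means "in $LK$", for an arbitrary fixed compact $K\subset U$. Constants may depend on $V,\beta,K$ and the shape $\Omega$ below, but not on $N$.

Write $X=\sum_i\delta_{x_i}$, $\mu_N=\mu(\cdot/L)$ and $\mathrm{Dis}=X-\mu_N$. We evaluate measures on both sets and functions. An *oval* is a convex body with smooth boundary of everywhere positive Gauss curvature, for example a ball.

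### 1.2 Predictions and previous results

There are three classical predictions for the charge $\mathrm{Dis}$ of a region of size $R$.

1. Its variance is of order $R^{d-1}$.
2. It is asymptotically Gaussian.
3. A charge $Q$ with $R^{d-1}\ll Q\ll R^d$ has probability $\exp(-(c+o(1))Q^3/R^{2d-2})$, with $c$ determined by the energy of an electric double layer.

Martin and Yalcin [MY] and Lebowitz [Le] derived the first two under clustering assumptions. The third is due to Jancovici, Lebowitz and Manificat [JLM].

The case $d=2$, $\beta=4\pi$ is determinantal. There Akemann, Byun and Ebke [ABE] proved that the variance is universal for radial potentials, and they also treated the symplectic analogue. Marzo, Molag and Ortega-Cerdà [MMO] removed the radial symmetry. Fenzl and Lambert [FL] obtained precise deviations for the Ginibre ensemble.

For arbitrary $\beta$, the best results I know are the following.

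* Leblé [L1] proved $\operatorname{Var}X(B_R)\le CR^2(\log R)^{-0.6}$ for the planar gas with uniform background.
* Lachièze-Rey [LR], building on Serfaty [Se], proved the upper bounds $CR$ for $d=2$ and $CR^2\log R$ for $d=3$. They hold for stationary limits. At finite $N$ they hold after averaging over the centre, for $R\le N^b$ with $b<1/(d(d+2))$.
* Armstrong and Serfaty [AS] and Thoma [Th] proved upper bounds on the tails of the charge. Thoma's include the regime $Q\gg R^d$ of [JLM]. They do not give the asymptotics in prediction 3.
* For the hierarchical model, Chatterjee [Ch] proved the surface law up to logarithms, and Nishry and Yakir [NY] proved the planar exponents of [JLM].

A fluid phase of the planar gas was recently established in [Fl]. The theorems below hold at every $\beta$ and assume nothing about the phase.

### 1.3 Results

**Theorem 1 (surface law).** *Let $\Omega$ be an oval. There are $c,C,R_0>0$ such that the following holds for all $N$ and $R\ge R_0$.*

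*(a) If $z+R\Omega$ is in the bulk, then $\operatorname{Var}X(z+R\Omega)\ge cR^{d-1}$.*

*(b) If $B(z_0,R)+R\Omega$ is in the bulk, then*

$$\frac1{|B_R|}\int_{B(z_0,R)}\mathbb E\big[\mathrm{Dis}(z+R\Omega)^2\big]\,dz\le CR^{d-1}.$$

So the variance is of exact order $R^{d-1}$ outside an arbitrarily small fraction of centres. For macroscopic regions the fluctuations have order $N^{1/4}$ in the plane and $N^{1/3}$ in space.

Next we pass to infinite volume. Fix $z_*\in U$. Let $z_N$ be possibly random points, independent of the gas, lying in a ball $B(Lz_*,o(L))$. A *state* of density $m=\mu(z_*)$ is a stationary subsequential limit in law of $\sum_i\delta_{x_i-z_N}$.

States exist: take $z_N$ uniform in $B(Lz_*,\sqrt L)$ and use Proposition 5(a) for tightness. For the planar gas with uniform background in a disc with hard wall, every bulk limit with deterministic $z_N$ is a state [L2].

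We use $\hat f(k)=\int fe^{-ik\cdot x}dx$. The spectral measure $S$ of a stationary process is defined by $\operatorname{Var}X(f)=\int|\hat f|^2dS$. Let $\mathcal F_\ell$ be generated by the configuration outside $B_\ell$, and let $\mathcal T=\bigcap_\ell\mathcal F_\ell$ be the tail $\sigma$-field. We write $n$ for the outer normal and $dA$ for surface measure.

**Theorem 2 (central limit theorem).** *Let $X$ be a state at any $\beta>0$, and let $\Omega$ be an oval. There is a translation-invariant random variable $\sigma\in(0,\infty)$ such that the following holds as $R\to\infty$.*

*(a) If $d=2$, then*

$$\frac{X(R\Omega)-m|R\Omega|}{\sigma\sqrt R}\Longrightarrow\mathcal N(0,1).$$

*Moreover $S$ has a density $s$, and*

$$\frac{\operatorname{Var}X(R\Omega)}R\longrightarrow\mathbb E\sigma^2=2\pi\int_{\partial\Omega}\int_{\mathbb R}\frac{s(tn)}{t^2}\,dt\,dA\in(0,\infty).$$

*(b) If $d=3$, then $\operatorname{Var}X(R\Omega)\asymp R^2$ and*

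$$\frac{X(R\Omega)-\mathbb E[X(R\Omega)\mid\mathcal T]}{\sigma R}\Longrightarrow\mathcal N(0,1).$$

In an ergodic state $\sigma$ is constant. The centring in (b) allows for crystalline order, and it equals $m|R\Omega|$ if the tail is trivial.

**Theorem 3 (cubic law).** *Let $\Omega$ be any bounded smooth domain, and let $\Omega_N=z_N+R_N\Omega$ be deterministic and in the bulk. Suppose $R_N^{d-1}\ll Q_N\ll R_N^d$. Then, for either sign,*

$$\log\mathbb P_N\big(\pm\mathrm{Dis}(\Omega_N)\ge Q_N\big)=-(1+o(1))\,\frac{\beta\,Q_N^3}{6\,\Sigma_N^2},\qquad\Sigma_N=\int_{\partial\Omega_N}\sqrt{\mu_N}\,dA .$$

The potential and the shape enter only through $\Sigma_N$. This is the same quantity that governs the determinantal variance in [ABE, MMO].

Theorem 2 rests on a general fact: a surface-order variance already forces a central limit theorem.

**Theorem 4.** *Let $X$ be any stationary point process in $\mathbb R^d$, $d\ge2$, with $\operatorname{Var}X(B_R)=O(R^{d-1})$. For an oval $\Omega$ put*

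$$W_R=R^{-(d-1)/2}\big(X(R\Omega)-\mathbb E[X(R\Omega)\mid\mathcal T]\big).$$

*There is a translation-invariant random variable $\sigma\ge0$ such that, in $L^1$ and for every real $t$,*

$$\mathbb E[W_R^2\mid\mathcal T]\to\sigma^2,\qquad\mathbb E[e^{itW_R}\mid\mathcal T]\to e^{-\sigma^2t^2/2}.$$

*On $\{\sigma=0\}$ we have $X=\mathbb E[X\mid\mathcal T]$ almost surely.*

Three questions are not settled here: the upper bound of Theorem 1 for one prescribed centre, whether $\sigma$ is constant in every state, and deviations with $R^{(d-1)/2}\ll Q\lesssim R^{d-1}$.

**Sources of ideas.** Local laws down to the microscopic scale are due to [AS]. Section 2 gives a short independent proof of the version we need, whose second step is a variant of Thoma's isotropic averaging [Th]. The Ward identity and its stress-tensor form follow [AHM, LS, Se]. Section 5 uses Stein's method for conditionally centred fields [Bo, CJ]. Central limit theorems without mixing rates are known for individual Fourier modes [PW, CPE]. Section 6 uses a Mermin–Wagner deformation, as do [Me, L2].

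## 2. Local estimates

Fix a radial probability density $\eta\in C_c^\infty(B_{1/2})$. Put $\theta=\eta*\eta$, $G=g*\theta$ and $\gamma=g-G$. By Newton's theorem $\gamma\ge0$ and $\gamma$ vanishes outside $B_1$. Also $|\nabla\gamma|\le C|x|^{1-d}$ and $|D^2\gamma|\le C|x|^{-d}$.

We need to allow a modified background. Call $f\in C_c^\infty(LU)$ *admissible* if $\nu=\mu_N-\Delta f$ satisfies $c_0\mu_N\le\nu\le\mu_N/c_0$ for a fixed $c_0\in(0,1)$. Let $\mathbb P_\nu\propto e^{\beta X(f)}\mathbb P_N$. Since $g*\nu=g*\mu_N+f$, the density of $\mathbb P_\nu$ is $Z^{-1}e^{-\beta(F+X(\zeta_N))}$, where $\zeta_N=L^2\zeta(\cdot/L)$ and

$$F=\sum_{i<j}g(x_i-x_j)-X(g*\nu)+\tfrac12\nu(g*\nu).$$

Let $\rho$ be the one-point function of $\mathbb P_\nu$, and define

$$h=g*(X-\nu),\qquad v=\eta*h,\qquad u=\theta*h,\qquad h_i=h-g(\cdot-x_i),$$

$$w_i=\sum_{j\ne i,\ |x_j-x_i|\le4}|x_j-x_i|^{2-d},\qquad\mathcal E(x)=\sum_{x_i\in B(x,3)}(1+w_i)+\int_{B(x,3)}|\nabla v|^2 .$$

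**Proposition 5.** *For large $N$, the following bounds hold under $\mathbb P_\nu$, uniformly in admissible $f$ and in the bulk.*

*(a) $c\le\rho(x)\le C$.*

*(b) $\mathbb E\,\mathcal E(x)^p\le C_p$ for every $p\ge1$.*

*(c) $\mathbb E|X(\varphi)-\nu(\varphi)|\le C\int|\nabla\varphi|$ for smooth $\varphi$ supported in the bulk. Likewise $\mathbb E|X(D)-\nu(D)|\le C|\partial D|$ for smooth domains $D$ in the bulk.*

*Proof.* **Step 1: a crude global bound.** The measure $X-\nu$ is neutral, so

$$\tfrac12\int|\nabla v|^2=\tfrac12\iint G(x-y)\,d(X-\nu)^{\otimes2}\le F+CN.$$

Under the product law $(\nu/N)^{\otimes N}$ we have $X(\zeta_N)=0$, and $F$ has mean $-\nu(g*\nu)/2N\le CN\log N$. Jensen's inequality gives $\log Z\ge-CN\log N$. Since $\int e^{-\beta\zeta_N}\le CN$, it follows that

$$\mathbb E\exp\Big(\frac\beta2\int|\nabla v|^2\Big)\le e^{CN\log N}.$$

Hence $\mathcal G=\{\int|\nabla v|^2\le C_1N\log N\}$ has probability at least $1-e^{-N}$ if $C_1$ is large. By Cauchy–Schwarz,

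$$|u(x)-u(y)|^2\le2\big(G(0)-G(x-y)\big)\int|\nabla v|^2.$$

So on $\mathcal G$, for $|x-y|\le L$,

$$|u(x)-u(y)|\le C\sqrt N\log N=o(L^2).\tag{2.1}$$

Since $|\nabla u|\le CN$ always, $\mathcal G^c$ is negligible in the moment bounds below.

**Step 2: upper bounds on the density.** For a configuration $X'$ of $N-1$ points put $h'=g*(X'-\nu)$. Since $\zeta_N=0$ on $LU$, there is a positive measure $\pi$ on such configurations for which

$$\mathbb E\sum_{x_i\in LU}\Phi(x_i,X-\delta_{x_i})=\int\!\!\int_{LU}\Phi(y,X')e^{-\beta h'(y)}\,dy\,d\pi\qquad(\Phi\ge0).\tag{2.2}$$

In particular $\rho(y)=\int e^{-\beta h'(y)}d\pi$. Let $w(y)=\sum_{x\in X',\,|x-y|\le4}|x-y|^{2-d}$.

By Newton's theorem and $\nu\le C$, the mean of $h'$ over $B(y,4)$ is at most $h'(y)+C$. Its mean over $B(y,8)$ is at most $h'(y)+C-cw(y)$. Jensen's inequality gives

$$e^{-\beta h'(y)}\le C\int_{B(y,4)}e^{-\beta h'},\qquad e^{cw(y)-\beta h'(y)}\le C\int_{B(y,8)}e^{-\beta h'}.\tag{2.3}$$

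The first inequality gives $\rho\le CN$. Now use the first when $X'(B(y,4))<k$, and the second otherwise. By (2.2),

$$\rho(y)\le Ck+Ce^{-ck/4}\sup_{B(y,8)}\rho.$$

Fix $k$ so that the last coefficient is at most $1/2$, and iterate $cL$ times. This gives $\rho\le C$ in the bulk. The second inequality in (2.3) then gives, for $\varphi\ge0$ supported in the bulk,

$$\mathbb E\sum_i\varphi(x_i)e^{cw_i}\le C\int\varphi .\tag{2.4}$$

If $x_i\in B(x,1)$, then $X(B(x,1))\le1+4w_i$. So (2.4) bounds all moments of the first term of $\mathcal E(x)$.

**Step 3: the field.** Fix $x$ in the bulk. Take $\epsilon,\alpha>0$ so small that $B(x,2\epsilon L)$ lies in a slightly larger bulk and $\nu>2d\alpha$ there. Work on $\mathcal G$. Let $x^*$ maximise $\tilde u(y)=u(y)-\alpha|y-x|^2$ over $\overline B(x,\epsilon L)$. By (2.1), $|x^*-x|=o(L)$. Therefore

$$0\ge\Delta\tilde u(x^*)=\theta*\nu(x^*)-\theta*X(x^*)-2d\alpha,$$

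so some particle $x_i$ lies in $B(x^*,1)$.

On $B(x^*,2)$ the function $\tilde u(x^*)-\tilde u$ is nonnegative and vanishes at the centre. Its Laplacian is bounded by $C(1+X(B(x^*,3)))\le C(1+w_i)$. Harnack's inequality for Poisson's equation gives $\tilde u(x^*)\le\tilde u(x_i)+C(1+w_i)$.

We also have $u(x)\le\tilde u(x^*)$ and $u(x_i)=\theta*h_i(x_i)+G(0)\le h_i(x_i)+C$. So on $\mathcal G$ some particle $x_i\in B(x,\epsilon L)$ satisfies

$$u(x)\le h_i(x_i)+C(1+w_i)-\alpha|x_i-x|^2.\tag{2.5}$$

Let $|y-x|\le1$ and put $a_i=h_i(x_i)-\theta*h_i(y)$. We have $u(y)=\theta*h_i(y)+G(y-x_i)$, and $-G$ grows at most logarithmically. Thus (2.5) yields

$$u(x)-u(y)\le a_i+C(1+w_i)-\tfrac\alpha2|x_i-x|^2 .$$

By (2.2) and Jensen's inequality,

$$\mathbb E\sum_i\varphi(x_i)e^{\beta a_i}=\int\varphi\cdot\int e^{-\beta\,\theta*h'(y)}d\pi\le(\theta*\rho)(y)\int\varphi\le C\int\varphi .$$

A union bound over $i$, using this and (2.4), gives for $t\ge0$

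$$\mathbb P\big(\mathcal G,\ u(x)-u(y)>t\big)\le C\int e^{-c(t+|z-x|^2)}dz\le Ce^{-ct}.$$

The same holds with $x$ and $y$ exchanged. The interior estimate

$$|\nabla u(x)|\le C\int_{B(x,1)}|u-u(x)|+C\sup_{B(x,1)}|\Delta u|$$

now bounds all moments of $\nabla u(x)$. Since $|\nabla v-\nabla u|(x)\le C(1+X(B(x,1)))$, part (b) follows.

Next, $\nabla h-\nabla u=\nabla\gamma*(X-\nu)$ with $\nabla\gamma\in L^1$. Hence $\mathbb E|\nabla h(x)|\le C$. The identity $X(\varphi)-\nu(\varphi)=\int\nabla\varphi\cdot\nabla h$ gives (c) for functions, and mollification gives it for domains.

**Step 4: the lower bound on $\rho$.** We have $\mathbb E|h(x)-u(x)|\le C$. Using also (2.4), we can fix $C'$ so that the following three conditions hold together with probability at least $1/2$:

* $\mathcal G$ occurs;
* $|h(x)-u(x)|\le C'$;
* $Cw_j\le C'+\frac\alpha4|x_j-x|^2$ for all $x_j\in B(x,\epsilon L)$, with $C$ as in (2.5).

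Since $h_i(x)\le h(x)+C+\frac\alpha2|x_i-x|^2$, the particle in (2.5) then satisfies $h_i(x_i)-h_i(x)\ge\frac\alpha4|x_i-x|^2-C''$. By (2.2),

$$c\le\mathbb E\sum_{x_i\in LU}e^{-\beta\alpha|x_i-x|^2/4}\,e^{\beta(h_i(x_i)-h_i(x))}\le C\rho(x).\qquad\blacksquare$$

## 3. Proof of Theorem 3

If $f$ is admissible and supported in the bulk, so is $tf$ for $0\le t\le1$. Put $\Lambda(t)=\log\mathbb E_Ne^{\beta t\,\mathrm{Dis}(f)}$. Proposition 5(c), with background $\mu_N-t\Delta f$, gives $\Lambda'(t)=\beta t\int|\nabla f|^2+O(\int|\nabla f|)$. Therefore

$$\Lambda(1)=\frac\beta2\int|\nabla f|^2+O\Big(\int|\nabla f|\Big).\tag{3.1}$$

We drop the index $N$ from $R,Q,\Sigma$. A *profile* is a smooth nonincreasing function $\phi$ on $\mathbb R$ that equals 1 near $-\infty$ and 0 near $+\infty$, and has $\sup\phi''<1$.

Let $\tau$ be $\sqrt{\mu_N}$ times the signed distance to $\partial\Omega_N$, taken positive outside. For $1\ll\sqrt\lambda\ll R$ define

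$$f_+=\lambda\,\phi(\tau/\sqrt\lambda),\qquad f_-=\lambda\,\phi(-\tau/\sqrt\lambda)-\lambda$$

in a layer of width $O(\sqrt\lambda)$ around $\partial\Omega_N$. Extend them by $\pm\lambda$ inside and by $0$ outside.

In the layer, $|\nabla\tau|^2=\mu_N+o(1)$ and $\Delta\tau=O(1/R)$. Hence $\Delta f_\pm=\mu_N\phi''(\pm\tau/\sqrt\lambda)+o(1)$, so $f_\pm$ is admissible, with $c_0$ depending on $\phi$. Normal coordinates give

$$\int|\nabla f_\pm|^2=\lambda^{3/2}\Sigma\Big(\int\phi'^2+o(1)\Big),\qquad\int|\nabla f_\pm|=O(\lambda\Sigma)=o(\lambda^{3/2}\Sigma).\tag{3.2}$$

The optimal shape is $\phi_0(t)=1$ for $t\le0$ and $\phi_0(t)=(1-t/\sqrt2)_+^2$ for $t\ge0$. It satisfies $\phi_0''\le1$ as a distribution, and

$$\int_0^\infty\phi_0=\frac{\sqrt2}3,\qquad\int\phi_0'^2=\frac{2\sqrt2}3,\qquad\phi_0'(0+)=-\sqrt2 .$$

**Upper bound.** Let $\phi$ be a mollification of $\phi_0((t-\epsilon)/(1+\epsilon))$ at scale $\epsilon/2$. It is a profile, equal to 1 on $(-\infty,0]$. So $f_\pm\mp\lambda1_{\Omega_N}$ is nonnegative, and its $\mu_N$-integral is $\lambda^{3/2}\Sigma(\int_0^\infty\phi+o(1))$. On the event $\{\pm\mathrm{Dis}(\Omega_N)\ge Q\}$ we therefore have

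$$\mathrm{Dis}(f_\pm)\ge\lambda Q-\lambda^{3/2}\Sigma\Big(\int_0^\infty\phi+o(1)\Big).$$

Markov's inequality with (3.1) and (3.2) gives

$$\log\mathbb P_N(\pm\mathrm{Dis}(\Omega_N)\ge Q)\le-\beta\lambda Q+\beta\lambda^{3/2}\Sigma\Big(\int_0^\infty\phi+\frac12\int\phi'^2+o(1)\Big).$$

Take $\lambda=Q^2/2\Sigma^2$, which satisfies $1\ll\sqrt\lambda\ll R$. As $N\to\infty$ and then $\epsilon\to0$, the right side divided by $\beta Q^3/\Sigma^2$ tends to $-\frac12+\frac13=-\frac16$.

**Lower bound.** Now mollify $\phi_0((t+\epsilon)/(1+\epsilon))$ at scale $\epsilon/2$, so that $\phi'(0)\to-\sqrt2$ as $\epsilon\to0$. Choose $\lambda$ with $\sqrt\lambda\,\Sigma\,|\phi'(0)|=(1+\epsilon)Q$, and let $\nu=\mu_N-\Delta f_\pm$. The divergence theorem gives

$$\nu(\Omega_N)-\mu_N(\Omega_N)=\pm(1+\epsilon)Q.$$

By Proposition 5(c), (3.2) and $Q\gg R^{d-1}$, the event

$$E=\Big\{\pm\mathrm{Dis}(\Omega_N)\ge Q,\ \ \mathrm{Dis}(f_\pm)\le(1+\epsilon)\int|\nabla f_\pm|^2\Big\}$$

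has $\mathbb P_\nu(E)\to1$. Since $\mathbb P_N(E)=\mathbb E_\nu[1_Ee^{\Lambda(1)-\beta\,\mathrm{Dis}(f_\pm)}]$, we get

$$\log\mathbb P_N(E)\ge-\beta\big(\tfrac12+\epsilon+o(1)\big)\lambda^{3/2}\Sigma\int\phi'^2 .$$

Divided by $\beta Q^3/\Sigma^2$, this also tends to $-\frac16$. ∎

## 4. Proof of Theorem 1

From now on $\nu=\mu_N$.

### 4.1 Fourier transforms of ovals

We use three classical consequences of stationary phase [He]. First,

$$|\hat1_{R\Omega}(k)|^2\le CR^{2d}(1+R|k|)^{-d-1}\le CR^{d-1}|k|^{-d-1}.\tag{4.1}$$

Second, for $k\ne0$ let $\kappa(k)$ be the Gauss curvature at the point of $\partial\Omega$ with normal $k/|k|$. Up to $o(1)$, $R^{(1-d)/2}\hat1_{R\Omega}(k)$ is a sum of two terms with squared moduli $(2\pi)^{d-1}|k|^{-d-1}/\kappa(\pm k)$. Their relative phase grows linearly in $R$. Hence

$$\lim_{T\to\infty}\frac1T\int_T^{2T}R^{1-d}|\hat1_{R\Omega}(k)|^2dR=J(k):=\frac{(2\pi)^{d-1}}{|k|^{d+1}}\Big(\frac1{\kappa(k)}+\frac1{\kappa(-k)}\Big).\tag{4.2}$$

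Third, the Fourier transform of a smooth measure on $\partial\Omega$ tends to zero at infinity.

### 4.2 Integration by parts and the lower bound

Let $\psi$ be a smooth vector field supported in the bulk. Put $\psi_i=\psi(x_i)$ and

$$D_\psi=\sum_i\psi_i\cdot\nabla_{x_i},\qquad\delta(\psi)=\beta D_\psi H-X(\operatorname{div}\psi).$$

Changing variables by the flow of $\psi$ gives

$$\mathbb E[D_\psi\Phi]=\mathbb E[\Phi\,\delta(\psi)].\tag{4.3}$$

Collisions cause no difficulty. The flow distorts distances by bounded factors, and $D_\psi H$ and $D_\psi^2H$ are bounded by $C_{N,\psi}(1+\sum_{i<j}|x_i-x_j|^{2-d})$.

Take $\Phi=\delta(\psi)$ in (4.3) and subtract the identity $\mathbb E\,\delta((\psi\cdot\nabla)\psi)=0$. This gives

$$\mathbb E\,\delta(\psi)^2=\mathbb E\big[\beta\operatorname{Hess}H(\psi,\psi)+X\big(\operatorname{tr}((D\psi)^2)\big)\big].\tag{4.4}$$

Write $M[\xi]=\xi\cdot M\xi$. Splitting $g=\gamma+G$, we find

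$$\begin{aligned}\operatorname{Hess}H(\psi,\psi)={}&\sum_{i<j}D^2\gamma(x_i-x_j)[\psi_i-\psi_j]-\sum_i(\gamma*D^2\mu_N)(x_i)[\psi_i]\\&+\sum_iD^2u(x_i)[\psi_i]-\sum_{i,j}\psi_i\cdot D^2G(x_i-x_j)\psi_j .\end{aligned}\tag{4.5}$$

Let $\|\varphi\|_*^2=\int\sup_{B(x,2)}|\varphi|^2dx$. We bound the four sums by Proposition 5(b).

* The first has expectation at most $C\|D\psi\|_*^2$, because $|x|^2|D^2\gamma(x)|\le C|x|^{2-d}$.
* The second has expectation $O(L^{-2}\|\psi\|_*^2)$.
* The third has expectation at most $C\|\psi\|_*^2$, because $D^2u=\nabla\eta*\nabla v$.
* The fourth, with its sign, is at most $\|\eta*(\psi X)\|_2^2$, because $-D^2G$ has Fourier transform $\hat\eta^2\,k\otimes k/|k|^2$. Its expectation is at most $C\|\psi\|_*^2$.

Therefore

$$\mathbb E\,\delta(\psi)^2\le C\big(\|\psi\|_*^2+\|D\psi\|_*^2\big).\tag{4.6}$$

To prove (a), let $t$ be the signed distance to $\partial(z+R\Omega)$. Let $\psi=\chi(t)\nabla t$, where $\chi\in C_c^\infty(-1,1)$ equals 1 near 0. Then $\mathbb E\,\delta(\psi)^2\le CR^{d-1}$. Approximate $1_{z+R\Omega}$ by smooth nonincreasing functions $\varphi$ of $t$. By (4.3) and $\rho\ge c$,

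$$\operatorname{Cov}(X(\varphi),\delta(\psi))=\int\rho\,\psi\cdot\nabla\varphi\le-cR^{d-1}.$$

Cauchy–Schwarz gives (a).

### 4.3 The upper bound

Put $\tilde\mu=\eta*\mu_N$, so that $\eta*X=\tilde\mu-\Delta v$. Split $g=\gamma+G$, write $\nabla u=\eta*\nabla v$, and integrate the term $-\int\Delta v\,\psi\cdot\nabla v$ by parts. The result is

$$\begin{aligned}D_\psi H={}&\int\tilde\mu\,\psi\cdot\nabla v+\int D\psi:\big(\nabla v\otimes\nabla v-\tfrac12|\nabla v|^2\mathrm{Id}\big)+\sum_{i<j}(\psi_i-\psi_j)\cdot\nabla\gamma(x_i-x_j)\\&+\sum_i\int\eta(y-x_i)\,(\psi_i-\psi(y))\cdot\nabla v(y)\,dy-X\big(\psi\cdot(\gamma*\nabla\mu_N)\big).\end{aligned}$$

Express each difference of values of $\psi$ as an integral of $D\psi$ along a segment of length at most 1. The second, third and fourth terms, and also $X(\operatorname{div}\psi)$, then become integrals of $D\psi$ against random matrix-valued measures. These measures do not depend on $\psi$, and their total variation in $B(x,1)$ is at most $C(1+\mathcal E(x))^2$.

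Choose $\psi=\nabla f/\tilde\mu$. The first term becomes $\int\nabla f\cdot\nabla v=\mathrm{Dis}(\eta*f)$. Since $\nabla\mu_N=O(1/L)$, we obtain

$$\mathrm{Dis}(\eta*f)=\beta^{-1}\delta(\nabla f/\tilde\mu)+\langle T,D^2f\rangle+L^{-1}\langle T',\nabla f\rangle.\tag{4.7}$$

The random measures $T,T'$ do not depend on $f$. Their total variations in unit balls of the bulk have bounded second moments.

Apply (4.7) to $f_z=\theta*1_{z+R\Omega}$ for $z\in B(z_0,R)$. By (4.6) the first term has second moment at most $CR^{d-1}$.

For the other two terms, restrict $T$ and $T'$ to $D=B(z_0,R+2)+R\Omega$. Then $\mathbb E\|\eta*T\|_2^2+\mathbb E\|\eta*T'\|_2^2\le CR^d$. Plancherel's theorem in the variable $z$ bounds the integrated second moment of these terms by

$$CR^d\,\sup_k\,\big(|k|^4+L^{-2}|k|^2\big)\,|\hat\eta(k)|^2\,|\hat1_{R\Omega}(k)|^2 .$$

By (4.1), the supremum is at most

$$CR^{d-1}\sup_k|k|^{3-d}|\hat\eta(k)|^2+CL^{-2}R^{2d-2}\le CR^{d-1},$$

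because $d\le3$ and $R\le CL$. This proves (b) with $\eta*\theta*1_{R\Omega}$ in place of $1_{R\Omega}$.

It remains to treat $r=1_{R\Omega}-\eta*\theta*1_{R\Omega}$. Since $|1-\hat\eta\hat\theta|\le C\min(|k|^2,1)$, (4.1) gives $|\hat r(k)|^2\le CR^{d-1}(1+|k|)^{-d-1}$. Let $\omega$ be the restriction of $\mathrm{Dis}$ to $D$. As $\hat\eta\ge c$ on $B_1$, for every $k_0$ we have

$$\int_{B(k_0,1)}\mathbb E|\hat\omega|^2\le C\,\mathbb E\|\eta*(e^{-ik_0\cdot x}\omega)\|_2^2\le C\,\mathbb E\big\|\eta*|\omega|\big\|_2^2\le CR^d.$$

Summing over a covering by unit balls gives

$$\int_{B(z_0,R)}\mathbb E\big[\mathrm{Dis}(r(\cdot-z))^2\big]dz\le C\int|\hat r|^2\,\mathbb E|\hat\omega|^2\le CR^{2d-1}.$$

This proves (b). ∎

## 5. Proof of Theorem 4

**Preliminaries.** As for every stationary process with local second moments, $\sup_kS(B(k,1))<\infty$. The hypothesis, (4.2) for the ball, and Fatou's lemma give

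$$S(\{0\})=0,\qquad\int|k|^{-d-1}dS<\infty.\tag{5.1}$$

For a random variable $F$, let $F_x$ be its translate, so that $X(f)_x=X(f(\cdot-x))$. Translations form a strongly continuous unitary group on $L^2$. The spectral theorem gives, for $a\in L^1(\mathbb R^d)$,

$$\Big\|\int a(x)F_x\,dx\Big\|_2\le\sup|\hat a|\,\|F\|_2.\tag{5.2}$$

Conditioning on $\mathcal T$ commutes with translations. Invariant events belong to $\mathcal T$ up to null sets: approximate such an event by a local event and translate it far away. Write $\bar X(f)=X(f)-\mathbb E[X(f)\mid\mathcal T]$. By (4.1) and (5.1), $\|W_R\|_2\le C$.

**Step 1: approximation by a conditionally centred sum.** Fix $\epsilon\in(0,1)$. Take a radial $\chi$ with $\hat\chi\in C_c^\infty(\mathbb R^d\setminus\{0\})$ and $0\le\hat\chi\le1$. Take a radial probability density $\varphi\in C_c^\infty$. Put

$$a_R=R^{-(d-1)/2}\,1_{R\Omega}*\chi,\qquad F=\bar X(\varphi),\qquad W=\bar X(a_R*\varphi)=\int a_R(x)F_x\,dx .$$

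By (4.1),

$$\|W_R-W\|_2^2\le C\int|1-\hat\chi\hat\varphi|^2|k|^{-d-1}dS.$$

By (5.1) we can choose $\chi,\varphi$ so that this is at most $\epsilon^2$ for all $R$. Next put

$$Y=F-\mathbb E[F\mid\mathcal F_\ell],\qquad W'=\int a_R(x)Y_x\,dx .$$

By (4.1), $\sup|\hat a_R|$ is bounded uniformly in $R$. This is the key use of curvature. Reverse martingale convergence gives $\mathbb E[F\mid\mathcal F_\ell]\to\mathbb E[F\mid\mathcal T]=0$ in $L^2$. So by (5.2) we can fix $\ell$ with $\|W-W'\|_2\le\epsilon$ for all $R$.

**Step 2: Stein's identity.** Since $\int\chi=0$, for every $p$ we have

$$|a_R(x)|\le C_pR^{-(d-1)/2}\big(1+\operatorname{dist}(x,R\,\partial\Omega)\big)^{-p}.\tag{5.3}$$

In particular $\int|a_R|\le CR^{(d-1)/2}$. Define

$$\xi^x=X\big((a_R*\varphi)1_{B(x,\ell)}\big),\qquad\Gamma_R=\int a_R(x)\,Y_x\,\xi^x\,dx.$$

The variable $W-\xi^x$ is determined by the configuration outside $B(x,\ell)$. Given that configuration, $Y_x$ has mean zero. Therefore

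$$\mathbb E[W'W\mid\mathcal T]=\mathbb E[\Gamma_R\mid\mathcal T],\tag{5.4}$$

$$\mathbb E[W'e^{itW}\mid\mathcal T]=\int a_R(x)\,\mathbb E\big[Y_xe^{itW}(1-e^{-it\xi^x})\,\big|\,\mathcal T\big]dx .$$

We have $|\xi^x|\le CR^{-(d-1)/2}X(B(x,\ell))$. Replacing $1-e^{-it\xi^x}$ by $it\xi^x$ thus costs at most

$$C_t\,\mathbb E\big[|Y|\,X(B_\ell)\min\big(1,R^{-(d-1)/2}X(B_\ell)\big)\big]$$

in $L^1$. This tends to zero by dominated convergence. So, in $L^1$,

$$\mathbb E[W'e^{itW}\mid\mathcal T]=it\,\mathbb E[\Gamma_Re^{itW}\mid\mathcal T]+o(1).\tag{5.5}$$

**Step 3: convergence of $\Gamma_R$.** For $y\in\partial\Omega$ with normal $n$, let $b_y=1_{\{x\cdot n<0\}}*\chi$ and

$$\Psi(y)=\int_{\mathbb R}b_y(rn)\,Y_{rn}\,X\big((b_y*\varphi)1_{B(rn,\ell)}\big)\,dr.$$

The map $y\mapsto\Psi(y)$ is continuous into $L^1$.

By (5.3), points at distance more than $M$ from $R\,\partial\Omega$ contribute $O(1/M)$ to $\Gamma_R$ in $L^1$, uniformly in $R$. For the remaining points use the coordinates $Ry+rn$, whose volume element is $(1+o(1))R^{d-1}dA(y)\,dr$. We have $(1_{R\Omega}*\chi)(Ry+x)\to b_y(x)$, uniformly in $y$ and bounded $x$. Hence

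$$\Gamma_R=\int_{\partial\Omega}\Psi(y)_{Ry}\,dA(y)+o(1)\quad\text{in }L^1.$$

Approximate $\Psi(y)$, uniformly in $L^1$, by finite sums of terms $q(y)Z$ with $q$ smooth and $Z\in L^2$. Let $Z^{\rm inv}$ be the projection of $Z$ onto the invariant variables, and let $S_Z$ be the finite spectral measure of $Z$. Then

$$\Big\|\int_{\partial\Omega}q(y)\,(Z-Z^{\rm inv})_{Ry}\,dA\Big\|_2^2=\int_{k\ne0}\big|\widehat{q\,dA}(Rk)\big|^2dS_Z\longrightarrow0 .$$

Consequently $\Gamma_R$ converges in $L^1$ to an invariant variable $\Gamma$.

**Step 4: conclusion.** By (5.4) and Step 1,

$$\limsup_R\big\|\mathbb E[W_R^2\mid\mathcal T]-\Gamma\big\|_1\le C\epsilon,$$

with $C$ independent of $\epsilon$. So $\mathbb E[W_R^2\mid\mathcal T]$ is Cauchy in $L^1$. Its limit $\sigma^2$ satisfies $\|\sigma^2-\Gamma\|_1\le C\epsilon$, and is therefore invariant.

Let $\Phi_R(t)=\mathbb E[e^{itW_R}\mid\mathcal T]$. By (5.5) and Step 1,

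$$\|\Phi_R'(t)+t\sigma^2\Phi_R(t)\|_1\le o(1)+C(1+|t|)\epsilon+|t|\,\mathbb E\big[\sigma^2\min(2,|t|\,|W-W_R|)\big].$$

The last term tends to zero with $\epsilon$, uniformly in $R$, because $\sigma^2\in L^1$. So the left side tends to zero as $R\to\infty$. It is also bounded by $C(1+|t|)$. Therefore

$$\Phi_R(t)-e^{-\sigma^2t^2/2}=\int_0^te^{-\sigma^2(t^2-r^2)/2}\big(\Phi_R'(r)+r\sigma^2\Phi_R(r)\big)dr\longrightarrow0\quad\text{in }L^1.$$

Finally, let $I$ be an invariant event, and let $S_I\le S$ be the spectral measure of $1_I\bar X$. Then $\mathbb E[1_IW_R^2]=\int R^{1-d}|\hat1_{R\Omega}|^2dS_I$. Average over $R$ and apply (4.2), with the domination provided by (4.1) and (5.1). This gives

$$\mathbb E[1_I\sigma^2]=\int J\,dS_I.\tag{5.6}$$

For $I=\{\sigma=0\}$ this forces $S_I=0$, so $\bar X=0$ on $I$. ∎

**Lemma 6.** *The spectral measure $\bar S$ of $\bar X$ is absolutely continuous.*

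*Proof.* Take $F$ and $Y$ as in Step 1. For large $|x|$ the variable $F_x$ is $\mathcal F_\ell$-measurable, so $\mathbb E[YF_x]=0$. The cross-spectral measure of $Y$ and $F$ thus has a compactly supported Fourier transform, and so is absolutely continuous. As $\ell\to\infty$, $Y\to F$ in $L^2$, and this measure converges in total variation to $|\hat\varphi|^2\bar S$. Since $\varphi$ can be concentrated arbitrarily near 0, the claim follows. ∎

## 6. Proof of Theorem 2

Let $X$ be a state. By Proposition 5(b), moments of local linear statistics converge along the defining subsequence. Theorem 1(b), with $z_0=z_N$, and stationarity give

$$\mathbb E\big(X(R\Omega)-m|R\Omega|\big)^2\le CR^{d-1}\tag{6.1}$$

for every oval. So Theorem 4 and (5.1) apply. It remains to show that $\sigma>0$, and that $\mathbb E[X\mid\mathcal T]=m\,dx$ when $d=2$.

For a smooth compactly supported vector field $\psi$, let

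$$\Theta(\psi)=\limsup_N\mathbb E\,\delta(\psi(\cdot-z_N))^2,$$

taken along the subsequence. This is finite by (4.6). We claim that for real $\varphi\in C_c^\infty$, real $t$, and $\mathcal T$-measurable $Z$ with $|Z|\le1$,

$$\big|t\,\mathbb E\big[Z\,X(\psi\cdot\nabla\varphi)\,e^{itX(\varphi)}\big]\big|\le\Theta(\psi)^{1/2}.\tag{6.2}$$

To see this, first let $Z$ be a continuous function, bounded by 1, of finitely many smooth linear statistics supported away from $\operatorname{supp}\psi$. It is constant along the flow of $\psi$. Apply (4.3) to $\Phi=Ze^{itX(\varphi)}$ and let $N\to\infty$. The general case follows by bounded approximation in probability.

### 6.1 Positivity of $\sigma$

Let $I=\{\sigma=0\}$. In (6.2) take $\psi=\nabla\varphi$ and $Z=1_Ie^{-it\mathbb E[X(\varphi)\mid\mathcal T]}$. By Theorem 4, $Ze^{itX(\varphi)}=1_I$. Letting $t\to\infty$ gives $\mathbb E[1_IX(|\nabla\varphi|^2)]=0$ for all $\varphi$. So $X$ is empty on $I$, and (6.1) forces $\mathbb P(I)=0$.

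Since $\sigma$ is tail measurable, Theorem 4 gives $W_R/\sigma\Rightarrow\mathcal N(0,1)$. Also $\liminf R^{1-d}\operatorname{Var}X(R\Omega)\ge\mathbb E\sigma^2>0$. Together with (6.1), this proves (b).

### 6.2 The planar case

**Lemma 7.** *If $d=2$ and $\operatorname{div}\psi=0$, then $\Theta(\psi)\le C\|D\psi\|_*^2$, with $C$ independent of $\psi$.*

*Proof.* By (4.4) and the estimates following (4.5), only the second line of (4.5) needs attention.

For $b\ge1$ put $\theta_b=b^{-2}\theta(\cdot/b)$, and split $G=G_b+G*\theta_b$. By Newton's theorem $G_b\in C_c^\infty$. We have $D^2(u*\theta_b)=\nabla u*\nabla\theta_b$ and $|D^2(G*\theta_b)|\le Cb^{-2}$. By Proposition 5(b), the part $G*\theta_b$ therefore contributes at most $C_\psi/b$ in expectation as $N\to\infty$.

In the contribution of $G_b$, the background term involves $G_b*D^2\mu_N$, which tends to zero. The expectation of the rest converges to

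$$E_b=\tfrac12\,\mathbb E\iint D^2G_b(x-y)[\psi(x)-\psi(y)]\,dX(x)\,dX(y).$$

Put

$$M_b(q)=-\widehat{D^2G_b}(q)=\hat\theta(q)\big(1-\hat\theta(bq)\big)\frac{q\otimes q}{|q|^2}.$$

Stationarity and Plancherel's theorem give

$$E_b=\frac1{2(2\pi)^2}\iint\overline{\hat\psi(k)}\cdot\big(M_b(q+k)+M_b(q-k)-2M_b(q)\big)\hat\psi(k)\ (m^2\delta_0+S)(dq)\,dk .$$

The atom at $q=0$ contributes nothing, because $M_b(0)=0$ and $k\cdot\hat\psi(k)=0$.

Uniformly in $b$, we have $|M_b|\le2$ and $|D^2M_b(q)|\le C|q|^{-2}(1+|q|)^{-1}$. For $|q|\ge2|k|$ the second difference of $M_b$ is thus at most $C|k|^2|q|^{-3}$. By (5.1), its $S$-integral over this region is at most $C|k|^2$.

The region $|q|<2|k|$ contributes at most $8S(B_{2|k|})\le C|k|^2$. Here we use (5.1) for small $k$ and $\sup_qS(B(q,1))<\infty$ for large $k$.

Hence $E_b\le C\int|D\psi|^2$, uniformly in $b$. Let $b\to\infty$. ∎

Fix a unit vector $e$ and a linear function $l$ with $\nabla^\perp l=e$. Let $\chi$ be smooth, equal to 1 on $(-\infty,1]$ and to 0 on $[2,\infty)$. Define

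$$\psi^{(j)}=\nabla^\perp\big(l(x)\,\chi(j^{-1}\log|x|)\big).$$

This field is divergence free and equals $e$ where $\log|x|\le j$. Its derivative is supported where $j\le\log|x|\le2j$, and is bounded there by $C/(j|x|)$. Lemma 7 gives $\Theta(\psi^{(j)})\le C/j$.

Letting $j\to\infty$ in (6.2) gives $\mathbb E[Z\,X(\partial_e\varphi)e^{itX(\varphi)}]=0$ for $t\ne0$. By continuity this also holds at $t=0$. Thus for every tail event $E$, the measure $\mathbb E[1_EX]$ has zero gradient and is a multiple of Lebesgue measure. By (6.1) the multiple is $m\,\mathbb P(E)$. Hence

$$\mathbb E[X\mid\mathcal T]=m\,dx .$$

The central limit theorem in (a) now follows from Section 6.1. Moreover $\bar S=S$, so $S$ has a density $s$ by Lemma 6. By Theorem 4 and (5.6),

$$R^{-1}\operatorname{Var}X(R\Omega)\to\mathbb E\sigma^2=\int J(k)s(k)\,dk.$$

Passing to polar coordinates and using $dA=dn/\kappa$ on $\partial\Omega$ gives the stated boundary integral. ∎

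## References

[ABE] G. Akemann, S.-S. Byun, M. Ebke, *Universality of the number variance in rotational invariant two-dimensional Coulomb gases*, arXiv:2206.08815.

[AHM] Y. Ameur, H. Hedenmalm, N. Makarov, *Random normal matrices and Ward identities*, Ann. Probab. 43 (2015).

[AS] S. Armstrong, S. Serfaty, *Local laws and rigidity for Coulomb gases at any temperature*, Ann. Probab. 49 (2021).

[Bo] E. Bolthausen, *On the central limit theorem for stationary mixing random fields*, Ann. Probab. 10 (1982).

[Ch] S. Chatterjee, *Rigidity of the three-dimensional hierarchical Coulomb gas*, arXiv:1708.01965.

[CJ] F. Comets, M. Janžura, *A central limit theorem for conditionally centred random fields with an application to Markov fields*, J. Appl. Probab. 35 (1998).

[CPE] *Completely positive entropy and Fourier central limit theorems for stationary random measures*, arXiv:2608.22342.

[FL] M. Fenzl, G. Lambert, *Precise deviations for disk counting statistics of invariant determinantal processes*, IMRN (2022).

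[Fl] *Existence of a fluid phase for the two-dimensional one-component plasma*, arXiv:2611.17174.

[He] C. S. Herz, *Fourier transforms related to convex sets*, Ann. of Math. 75 (1962).

[JLM] B. Jancovici, J. L. Lebowitz, G. Manificat, *Large charge fluctuations in classical Coulomb systems*, J. Stat. Phys. 72 (1993).

[L1] T. Leblé, *The two-dimensional one-component plasma is hyperuniform*, arXiv:2104.05109.

[L2] T. Leblé, *DLR equations, number-rigidity and translation-invariance for infinite-volume limit points of the 2DOCP*, arXiv:2410.04958.

[Le] J. L. Lebowitz, *Charge fluctuations in Coulomb systems*, Phys. Rev. A 27 (1983).

[LR] R. Lachièze-Rey, *From smooth to discontinuous kernels: a variance transfer principle for hyperuniform processes*, arXiv:2606.22940.

[LS] T. Leblé, S. Serfaty, *Fluctuations of two dimensional Coulomb gases*, Geom. Funct. Anal. 28 (2018).

[Me] N. D. Mermin, *Crystalline order in two dimensions*, Phys. Rev. 176 (1968).

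[MMO] J. Marzo, L. Molag, J. Ortega-Cerdà, *Universality for fluctuations of counting statistics of random normal matrices* (2025).

[MY] Ph. A. Martin, T. Yalcin, *The charge fluctuations in classical Coulomb systems*, J. Stat. Phys. 22 (1980).

[NY] A. Nishry, O. Yakir, *Large charge fluctuations in the hierarchical Coulomb gas*, arXiv:2403.03603.

[PW] M. Peligrad, W. B. Wu, *Central limit theorem for Fourier transforms of stationary processes*, Ann. Probab. 38 (2010).

[Se] S. Serfaty, *Gaussian fluctuations and free energy expansion for Coulomb gases at any temperature*, Ann. Inst. H. Poincaré Probab. Statist. 59 (2023).

[Th] E. Thoma, *Overcrowding and separation estimates for the Coulomb gas*, arXiv:2210.05902.
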